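\documentclass[12pt,reqno]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\haus}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\exc}{\mathbf{e}}
\newcommand{\eps}{\epsilon}
\newcommand{\del}{\partial}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\sint}{\operatorname{int}}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}
\title[Capillary hypersurfaces in polyhedral domains]{Sharp regularity of capillary hypersurfaces in locally polyhedral domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

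\begin{abstract}
We prove an $\eps$-regularity theorem for energy-minimizing capillary hypersurfaces at corners of every codimension. Under a Concus--Finn condition on the contact angles, we deduce that a minimizer in an $(n+1)$-dimensional locally polyhedral domain is $C^{1,\alpha}$ up to the boundary outside a set of dimension $n-3$. This bound is attained for every contact angle. Away from vertices, singularities first occur in ambient dimension five. They do so even when all dihedral angles are right angles, where the free-boundary problem is regular through dimension seven.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

This paper concerns the interface $M$ of a liquid $E$ at rest in a container $\Omega^{n+1}$ with edges and corners. The set $E$ minimizes, possibly under a volume constraint, the energy
\begin{equation}\label{eqn:energy}
\cA(E) = \haus^n(\del^*E \cap \sint\Omega) - \int_{\del\Omega} \sigma 1_E \, d\haus^n + \int_E h ,
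\end{equation}
where $h$ is bounded and $\sigma = \cos\theta$ prescribes the contact angle $\theta$. The angle may differ from face to face. The free-boundary problem is the case $\sigma = 0$.

Along a smooth wall, Taylor \cite{Ta} proved regularity when $n = 2$, and De Philippis--Maggi \cite{DM} proved $\eps$-regularity in all dimensions. The singular set there has dimension at most $n-4$ by Chodosh--Edelen--Li \cite{CEL}, and at most $n-5$ by the classification of cones of Wang--Zhang \cite{WZ}. Firester--Tsiamis--Wang \cite{FTW} found singular minimizers in ambient dimension $8$, and conjecture the bound $n-7$.

At corners the theory has been largely two-dimensional. Simon \cite{Si} and Lieberman \cite{Lie} proved regularity of capillary graphs over a planar wedge, and Concus--Finn \cite{CF} determined the contact angles for which this is possible. Higher dimensions arise in Gromov's use of capillary hypersurfaces in polyhedra to study scalar curvature \cite{Gr}, a program for which Li \cite{Li} proved the regularity needed when $n = 2$.

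For $\sigma = 0$, Edelen--Li \cite{EL} established an Allard-type theorem in locally polyhedral domains of any dimension. They bounded the singular set of a minimizer by $n-2$ in general and by $n-7$ for right dihedral angles, and conjectured $n-7$ for all non-obtuse domains. Leonardi--Vianello \cite{LV1} showed that two-dimensional free-boundary minimizers avoid convex vertices, which together with \cite{EL} lowers $n-2$ to $n-3$. Edelen--Li asked whether their techniques extend to the capillary problem, and pointed out that the sharp regularity of capillary minimizers was unknown in higher dimensions. We determine it in the class of locally polyhedral domains.

\vspace{3mm}

Write $N_j$ for the outer unit normal of the $j$-th face, and $\sigma_j$ for the restriction of $\sigma$ to that face. Young's law reads $\nu_E \cdot N_j = -\sigma_j$. Our standing assumption is that
\begin{equation}\label{eqn:CF}
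\begin{gathered}
\text{near each point of $\Omega$ there is a Lipschitz vector field $b$}\\
\text{with $|b| < 1$, and $b \cdot N_j = -\sigma_j$ on the $j$-th face.}
\end{gathered}\tag{CF}
\end{equation}
This always holds if $\sigma = 0$. For Lipschitz $\sigma_j$, it says $|\sigma| < 1$ on a smooth wall, and on an edge of opening $\omega$ it is the Concus--Finn condition $|\theta_1 + \theta_2 - \pi| < \omega < \pi - |\theta_1 - \theta_2|$. Its pointwise form is necessary for regularity (Remark \ref{rem:CF}).

Our first result says that a minimizer close to a plane is a graph, up to every corner.

\begin{theorem}\label{thm:teaser}
Let $\Omega = \Omega_0 \times \R$ be a polyhedral cone domain, with $h = 0$ and $\sigma$ constant on each face. Let $u_0$ be a linear function on $\Omega_0$ whose subgraph $E_0$ satisfies Young's law on every face. Suppose $E_i$ minimize $\cA$ in $B_1$, and $E_i \to E_0$ in $L^1(B_1)$.

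Then for $i$ large, $E_i$ coincides in $B_{1/2}$ with the subgraph of a function $u_i$, and $u_i \to u_0$ in $C^{1,\alpha}$ up to $\del\Omega_0$, for some $\alpha > 0$.
\end{theorem}

The precise version, Theorem \ref{thm:main}, allows curved domains, variable angles, and arbitrary elliptic surface tensions. To state our main application, let $\del_i\Omega$ be the set of points near which $\Omega$ is modelled on a cone with at most $i$ independent translation symmetries. Thus $\del_i\Omega$ is at most $i$-dimensional, and $\del_0\Omega$ is the set of vertices.

\begin{theorem}[Partial regularity]\label{thm:partial}
Let $\Omega$ be a $C^2$ locally polyhedral domain in a Riemannian $(n+1)$-manifold, and assume \eqref{eqn:CF}. Let $E$ minimize $\cA$, with or without a volume constraint. Then $M$ is a $C^{1,\alpha}$ hypersurface, transverse to all strata of $\Omega$ and satisfying Young's law, outside a closed set $\sing M$, and:
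\begin{enumerate}
\item if $n \leq 2$, then $\sing M = \emptyset$;
\item if $n = 3$, then $\sing M \subset \del_0\Omega$;
\item if $n \geq 4$, then $\dim \sing M \leq n-3$ and $\dim(\sing M \setminus \del_{n-3}\Omega) \leq n-4$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Sharpness]\label{thm:sharp}
In each of the following examples \eqref{eqn:CF} holds and $h = 0$.
\begin{enumerate}
\item For every constant angle $\theta \in (0, \pi)$, some simplicial cone in $\R^4$ contains a minimizing cone whose interface is connected away from $0$ and is not planar.
\item So does the orthant $[0,\infty)^4$, with $\sigma = (s, s, -s, -s)$, for all $s < 1/2$ close to $1/2$.
\item In $[0,\infty)^4 \times \R$, for every constant angle with $\sqrt{3/17} \leq \cos\theta < 1/2$, there is a minimizer whose interface consists of two planar sheets which touch at one point. For every $\theta \neq \pi/2$ the same is true in $K \times \R$, for some simplicial cone $K \subset \R^4$, which is non-obtuse if $|\cos\theta| < 1/2$.
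\end{enumerate}
\end{theorem}

Taking products with $\R^{n-3}$ shows that the bound $n-3$ is optimal for every $n \geq 3$ and every contact angle. This includes the free-boundary problem of \cite{EL}. Part (3) shows that Theorem \ref{thm:partial}(2) fails when $n = 4$, even topologically. Parts (2) and (3) show that the codimension-seven theorem and conjecture of \cite{EL} have no capillary counterpart. For non-obtuse domains, an arbitrarily small departure from $\theta = \pi/2$ is enough.

The closest earlier examples are hyperplanes through the tip of a wide \emph{circular} cone, with $\sigma = 0$. These are stable in $\R^4$ by Leonardi--Vianello \cite{LV2}, and minimizing from $\R^5$ on by Vianello \cite{Vi}; see also Morgan \cite{Mo}. Our examples have no tangent plane at the singular point.

\vspace{3mm}

The method of \cite{EL} rests on Moser iteration for the height, which satisfies a Neumann condition on $M$ only when $\sigma = 0$. We instead absorb the wetting energy into an anisotropic integrand, as in \cite{DM}, and compare with sets obtained by compressing $E$ vertically. Letting the decay ratio depend on the configuration allows one compactness argument to treat all strata together.

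The main difficulty in Theorem \ref{thm:partial} is that the link of a minimizing cone can have obtuse corners, even in an orthant. Its curvature may be unbounded there, which obstructs Simons' argument. We use instead a spectral gap: a translation gives a Jacobi field, and a Lichnerowicz-type estimate places the ground state at least $2/3$ below it.

Two questions of \cite{EL} are not settled here. We do not treat stationary surfaces, for which see \cite{DEGL} in smooth containers. Nor do we find the optimal bound along a smooth wall.

\section{Notation and preliminaries}

We use the standard theory of sets of finite perimeter \cite{Ma}. Perimeters are taken relative to $\sint\Omega$, $\nu_E$ is the outer unit normal, and $M$ is the closure of $\del^*E \cap \sint\Omega$. Constants $c \geq 1$ may change from line to line.

\subsection{Polyhedral domains}

Following \cite{EL}, a \emph{polyhedral cone domain} is a set $\Omega = \bigcap_j \{ x \cdot N_j \leq 0 \} \subset \R^{n+1}$ with non-empty interior, where the intersection is finite and irredundant. Its \emph{spine} is $S(\Omega) = \bigcap_j N_j^\perp$. We have $\Omega = K \times S(\Omega)$, where $K$ is \emph{pointed}, meaning that it contains no line.

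A closed domain in a Riemannian manifold is \emph{$C^2$ locally polyhedral} if around each of its points $x$ some $C^2$ chart, whose differential at $x$ is an isometry, takes it to a polyhedral cone domain $T_x\Omega$ and takes $x$ to $0$. We set $\del_i\Omega = \{ x : \dim S(T_x\Omega) \leq i \}$.

\begin{definition}
A point $x \in M$ is \emph{regular} if near $x$, in such a chart, $E$ is the subgraph of a $C^{1,\alpha}$ function in a direction belonging to $S(T_x\Omega)$, for some $\alpha > 0$. The other points of $M$ form $\sing M$.
\end{definition}

\begin{remark}\label{rem:CF}
At a regular point, subtracting from $\nu_E$ its projection to the spine gives a vector $b$ with $|b| < 1$ and $b \cdot N_j = -\sigma_j$. Conversely, suppose the $N_j$ at a point are linearly independent and the $\sigma_j$ are Lipschitz. If such a vector exists at that point then \eqref{eqn:CF} holds nearby: extend the $N_j$ and $\sigma_j$, and solve for $b$ in the span of the $N_j$.
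\end{remark}

\subsection{Elliptic integrands}

Fix $\lambda \geq 1$. We consider integrands $\Phi(x, \nu)$ which are positively $1$-homogeneous in $\nu$, but not necessarily even. We write $D\Phi$ for the derivative in $\nu$, and require for $|\nu| = 1$ that
\[
\Phi \geq \lambda^{-1}, \qquad \|\Phi(x, \cdot)\|_{C^3(S^n)} \leq \lambda, \qquad D^2\Phi(x,\nu) \geq \lambda^{-1} \text{ on } \nu^\perp .
\]
For unit vectors $\nu, \nu'$ we then have
\begin{equation}\label{eqn:convex}
c^{-1}|\nu - \nu'|^2 \leq \Phi(x,\nu) - D\Phi(x,\nu')\cdot\nu \leq c|\nu - \nu'|^2 .
\end{equation}
Put $\Phi(E; U) = \int_{\del^*E \cap \sint\Omega \cap U} \Phi(x, \nu_E)\,d\haus^n$.

\begin{definition}
Let $\Omega$ be a polyhedral cone domain. We call $E \subset \Omega$ a \emph{$(\Phi,\kappa)$-minimizer} in a ball $B$ if $D\Phi$ is $\kappa$-Lipschitz in $x$, and
\[
\Phi(E; B) \leq \Phi(F; B) + \kappa |E \Delta F| \qquad \text{whenever } F \subset \Omega, \ E \Delta F \subset\subset B.
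\]
Its \emph{excess} is $\exc(x, r, \nu) = r^{-n}\int_{M \cap B_r(x)} |\nu_E - \nu|^2 \,d\haus^n$.
\end{definition}

Rescaling $B_r$ to $B_1$ replaces $\kappa$ by $\kappa r$. Under \eqref{eqn:CF}, the divergence theorem shows that, up to a term unchanged by local variations,
\[
\cA(E) = \int_{\del^*E \cap \sint\Omega} (1 - b\cdot\nu_E) + \int_E (h + \dv b).
\]
So in a small chart a capillary minimizer is a $(\Phi,\kappa)$-minimizer. A volume constraint only increases $\kappa$; see \cite[Example 21.3]{Ma}.

\begin{lemma}\label{lem:basic}
Let $\Omega$ be a polyhedral cone domain.
\begin{enumerate}
\item If $E$ is a $(\Phi,\kappa)$-minimizer in $B_r(x)$, $x \in M$, and $\kappa r \leq 1$, then $E$ and $\Omega \setminus E$ each have volume at least $r^{n+1}/c$ in $B_r(x)$, and $r^n/c \leq \haus^n(M \cap B_r(x)) \leq cr^n$. Here $c = c(\Omega,\lambda)$.
\item Let $E_i$ be $(\Phi_i,\kappa_i)$-minimizers in $B_1$ with $\kappa_i \to 0$. Along a subsequence $\Phi_i \to \Phi$, and $E_i$ converges in $L^1$ to a minimizer $E$ of $\Phi$. Moreover $\Phi_i(E_i; \cdot) \to \Phi(E; \cdot)$ as Radon measures on $B_1$, and $M_i \to M$ locally in Hausdorff distance.
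\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Phi$ has no wall term, the interior proofs \cite[Chapter 21]{Ma} apply. Let $m(s) = |E \cap B_s(x)|$. Comparison with $E \setminus B_s(x)$ gives $\Phi(E; B_s(x)) \leq \lambda m' + \kappa m$, which is the upper bound. The isoperimetric inequality in $\Omega$ then gives $m^{n/(n+1)} \leq cm'$ for $s \leq r/c$, and hence the volume bound. The same applies to $\Omega \setminus E$. The lower perimeter bound is the relative isoperimetric inequality in the convex set $\Omega \cap B_r(x)$, which contains a ball of radius $r/c$. It implies that $M$ and $\del^*E \cap \sint\Omega$ agree $\haus^n$-a.e.

For (2), glue a competitor for $E$ inside $B_s$ to $E_i$ outside $B_s$. For a.e. $s$ the cost along $\del B_s$ tends to zero. With lower semi-continuity this shows that $E$ minimizes and, taking $E$ itself as competitor, that the energies converge. Hausdorff convergence follows from (1).
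\end{proof}

\section{Main theorem}\label{sec:main}

For a general integrand, Young's law asks that $D\Phi(x,\nu_E)$ be tangent to the wall. For $\Phi = |\nu| - b\cdot\nu$ this vector is $\nu_E - b$.

\begin{theorem}[$\eps$-regularity]\label{thm:main}
Let $\Omega$ be a polyhedral cone domain. There are positive constants $\delta, r_0, \alpha, c$, depending on $\Omega$ and $\lambda$, with the following property. Let $E$ be a $(\Phi,\kappa)$-minimizer in $B_1$, let $\nu_0$ be a unit vector with $e := D\Phi(0,\nu_0) \in S(\Omega)$, and suppose
\begin{equation}\label{eqn:main-hyp}
\big| (E \Delta \{ x\cdot\nu_0 < 0 \}) \cap \Omega \cap B_1 \big| + \kappa \leq \delta .
\end{equation}
Then in the cylinder $\{ x + te : x \in \nu_0^\perp \cap \Omega \cap B_{r_0},\ |t| < r_0 \}$ we have $E = \{ t < u(x) \}$, where
\begin{equation}\label{eqn:main-concl}
\|Du\|_{C^{0,\alpha}} \leq c\,\big(\exc(0, 3/4, \nu_0) + \kappa\big)^{1/2} .
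\end{equation}
At each point $y$ of the graph, $D\Phi(y,\nu_E(y)) \in S(T_y\Omega)$. Both $\sup|u|$ and the right side of \eqref{eqn:main-concl} tend to zero with the left side of \eqref{eqn:main-hyp}.
\end{theorem}

\begin{remark}\label{rem:adjust}
The map $D\Phi(x,\cdot)$ takes $S^n$ diffeomorphically to the boundary of a uniformly convex body with $0$ in its interior. So for every $x$ there is a unique unit $\nu$ for which $D\Phi(x,\nu)$ is a positive multiple of $e$, and $|\nu - \nu_0| \leq c\kappa$. In the same way we can adjust $\nu_0$ when the integrand is perturbed.
\end{remark}

Theorem \ref{thm:teaser} follows. Indeed \eqref{eqn:CF} holds with $b$ the component of $\nu_{E_0}$ orthogonal to the factor $\R$, and we apply Theorem \ref{thm:main} in $T_x\Omega$, at a small scale, for finitely many points $x$ of the limit plane.

\subsection{Outline of proof}

Section \ref{sec:linear} records the decay of Neumann harmonic functions in convex cones. In Section \ref{sec:decay} we transfer this to the excess, and in Section \ref{sec:reg} we iterate to prove Theorem \ref{thm:main}. Section \ref{sec:cones} classifies low-dimensional minimizing cones and proves Theorem \ref{thm:partial}. Section \ref{sec:examples} constructs the examples, and uses none of Sections \ref{sec:decay}--\ref{sec:cones} beyond notation.

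\section{The linearized problem}\label{sec:linear}

The next lemma is the result we take from Edelen--Li, and is where the convexity of the model cones enters the $\eps$-regularity theorem.

\begin{lemma}[{\cite[Theorem 5.1, Proposition 5.3]{EL}}]\label{lem:linear}
Let $K \subset \R^n$ be a polyhedral cone domain, and let $v \in W^{1,2}(K \cap B_1)$ be weakly harmonic with Neumann condition on $\del K$. There is $a \in S(K)$ such that
\[
\int_{K \cap B_\rho} |Dv - a|^2 \leq c\rho^{n+2\gamma}\int_{K \cap B_1}|Dv|^2 \qquad \forall \rho < 1 .
\]
Here $\gamma > 0$ is as follows. Let $l$ be the dimension of the pointed factor of $K$. If $l \leq 1$ then $\gamma = 1$. Otherwise the first non-zero Neumann eigenvalue of the link of that factor equals $k(k+l-2)$ for some $k > 1$, and $\gamma = \min\{k-1, 1\}$.
\end{lemma}

This eigenvalue varies continuously under linear changes of the cone. Hence $\gamma$ has a positive lower bound over all linear images, of bounded distortion, of finitely many cones.

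We also need the Schauder estimate at a convex corner (compare \cite{Lie}). Let $Q$ be a compact surface with a H\"older metric, which is locally $C^{1,\alpha}$-diffeomorphic to a plane, a half-plane, or a sector of angle less than $\pi$. Let $a$ be a positive H\"older function. If $\dv(a\nabla u - F) = g$ weakly, with zero flux on $\del Q$, then for $\alpha$ small
\begin{equation}\label{eqn:schauder}
\|u\|_{C^{1,\alpha}(Q)} \leq c\big( \|u\|_{L^2} + \|F\|_{C^{0,\alpha}} + \|g\|_{L^\infty} \big).
\end{equation}
This follows from Lemma \ref{lem:linear} by Campanato's method. After freezing the coefficients and changing coordinates linearly the sector is still convex, and a constant $F$ is removed by subtracting a linear function.

\section{Excess decay}\label{sec:decay}

Fix a polyhedral cone domain $\Omega$. We call a unit vector $\nu$ \emph{admissible in $B_r(x)$} if $D\Phi(x,\nu)\cdot N_j = 0$ for each $j$ such that the hyperplane $N_j^\perp$ meets $B_r(x)$.

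\begin{prop}\label{prop:decay}
There are $\alpha \in (0,1/2)$ and $\eps > 0$, depending on $\Omega$ and $\lambda$, with the following property. Let $E$ be a $(\Phi,\kappa)$-minimizer in $B_r(x)$ with $x \in M$, let $\nu$ be admissible in $B_r(x)$, and suppose
\[
\max\{ \exc(x,r,\nu),\ \kappa r/\eps \} \leq \cE, \qquad 0 < \cE \leq \eps .
\]
Then there are $\rho \in [\eps, 1/2]$ and $\nu'$ admissible in $B_{\rho r}(x)$ such that
\[
\max\{ \exc(x,\rho r,\nu'),\ \kappa\rho r/\eps \} \leq \rho^{2\alpha}\cE .
\]
\end{prop}

\begin{proof}
The term involving $\kappa$ decays automatically. Suppose the assertion fails for $\eps_i \to 0$, with data $E_i, \Phi_i, \kappa_i, \nu_i, \cE_i$. We specify $\alpha$ in Step 4. After translating and dilating, the ball is $B_1$, $\kappa_i = o(\cE_i)$, and the domain is $\bigcap_j \{ x\cdot N_j \leq d_{j,i} \}$ with $d_{j,i} \geq 0$. Passing to a subsequence, $d_{j,i} \to d_j \in [0,\infty]$, and the set of $j$ with $d_{j,i} < 1$ is fixed. We discard the other constraints, which are inactive in $B_1$. The domain is then invariant in the direction $D\Phi_i(0,\nu_i)$.

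\textbf{Step 1: Normalization.} Write $\Phi_i = \Phi_i(0,\cdot)$. We apply linear maps of distortion at most $c(n,\lambda)$, which we may assume converge, and multiply the integrands by constants. In this way we arrange that
\[
\nu_i = e_{n+1} = D\Phi_i(e_{n+1}), \qquad D^2\Phi_i(e_{n+1}) = \mathrm{Id} \ \text{ on } \R^n,
\]
and that the image of $B_1$ contains $B_2^n \times (-2,2)$. Excesses and radii change by bounded factors, and tangency of $D\Phi_i$ to a face is preserved. The domain becomes $K_i \times \R$, where the convex polyhedra $K_i \ni 0$ converge to a polyhedron $K$ with non-empty interior. Write points as $(x,t)$ and normals as $(\bar\nu,\nu_{n+1})$, and put $D_i = \sint K_i \cap B_1^n$, $D = \sint K \cap B_1^n$.

Any limit of the $E_i$ has normal $e_{n+1}$, so by Lemma \ref{lem:basic}(1) it is $\{t < 0\}$. From now on we work in $B_1^n \times (-1,1)$. By the same lemma there are $\delta_i \to 0$ such that $\{ t < -\delta_i \} \subset E_i \subset \{ t < \delta_i \}$ over $D_i$. In particular, the integral of $\nu_{n+1}$ over the part of $M_i$ above a Borel set $A \subset D_i$ is $|A|$. Define
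\[
W_i(\nu) = \Phi_i(\nu) - \nu_{n+1}, \qquad \mu_i(A) = \int_{M_i \cap (A \times \R)} W_i(\nu_{E_i}) .
\]
By \eqref{eqn:convex}, $W_i$ is comparable to $|\nu - e_{n+1}|^2$ on $S^n$, so $\mu_i(D_i) \leq c\cE_i$. Also $W_i(-p,1) = \frac12|p|^2 + O(|p|^3)$ for small $p$. Among competitors of bounded perimeter, $E_i$ minimizes $\int W_i$ up to an error $c\kappa_i = o(\cE_i)$.

\textbf{Step 2: Convergence of the heights.} Let
\[
u_i(x) = \int_{-1}^1 \big(1_{E_i}(x,t) - 1_{\{t<0\}}\big)\,dt .
\]
Then $|u_i| \leq \delta_i$, and $Du_i$ is the projection to $D_i$ of the measure $-\bar\nu\,\haus^n \llcorner M_i$.

Call a point of $\del^*E_i$ \emph{steep} if $\nu_{n+1} < 1/2$. Let $G_i$ be the set of $x \in D_i$ above which $\del^*E_i$ has exactly one point, this point not being steep. For a.e. $x \in G_i$ the point is $(x,u_i(x))$. Almost every vertical line has one more crossing with $\nu_{n+1} > 0$ than with $\nu_{n+1} < 0$. So above a.e. $x \notin G_i$ there are at most twice as many non-steep points as steep ones. The area formula gives
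\begin{equation}\label{eqn:bad}
\haus^n\big(M_i \cap ((A \setminus G_i)\times\R)\big) \leq c\mu_i(A).
\end{equation}
Put $p_i = -\bar\nu/\nu_{n+1}$ on $G_i$, and $p_i = 0$ elsewhere. Then
\[
Du_i = p_i\,dx + m_i, \qquad |m_i| \leq c\mu_i, \qquad |p_i|^2dx \leq c\mu_i .
\]

Let $c_i$ be a median of $u_i$ on $D_i$, and $v_i = \cE_i^{-1/2}(u_i - c_i)$. By the chain rule in $BV$,
\[
|D(v_i|v_i|)|(D_i) \leq 2\cE_i^{-1/2}\Big( \int |v_i||p_i| + \|v_i\|_\infty |m_i|(D_i) \Big) \leq c\|v_i\|_{L^2} + c\delta_i .
\]
The Sobolev--Poincar\'e inequality holds uniformly on the convex sets $D_i$, and $v_i|v_i|$ has median zero. Hence the $v_i$ are bounded in $L^q$ for some $q > 2$. They are also bounded in $BV$. Extend them by zero. Along a subsequence, $v_i \to v$ strongly in $L^2$. Since $\cE_i^{-1/2}m_i \to 0$, we have $v \in W^{1,2}(D)$ and $\cE_i^{-1/2}p_i \to 1_D Dv$ weakly in $L^2$.

We may also assume that $\cE_i^{-1}\mu_i \to \mu$ as measures on $B_1^n$. Setting $p_i = 0$ where $|p_i| > \cE_i^{1/4}$ does not change the weak limit above. So the expansion of $W_i$ and lower semi-continuity give
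\begin{equation}\label{eqn:lsc}
\mu \geq \tfrac12 1_D|Dv|^2dx .
\end{equation}

\textbf{Step 3: Comparison.} Take $w \in C^\infty(\R^n)$ and $0 < r < s < 1$, and put $\ell_i = c_i + \cE_i^{1/2}w$. Let $\chi : \R^n \to [0,1]$ be smooth, vanish exactly on $\overline{B_r}$, and equal $1$ outside a compact subset of $B_s$. Over $\overline{B_r}$, let $F_i$ be the subgraph of $\ell_i$. Elsewhere, let $F_i$ be bounded by the image of $M_i$ under
\[
(x,t) \mapsto (x,\ \chi t + (1-\chi)\ell_i).
\]
The traces match over $\del B_r$, so $F_i$ is a competitor for $E_i$. The cofactor matrix of this map sends $\nu$ to
\[
(\chi\bar\nu - \nu_{n+1}g_i,\ \nu_{n+1}), \qquad g_i = (t - \ell_i)D\chi + (1-\chi)D\ell_i ,
\]
and $g_i \to 0$ uniformly on $M_i$. The value of $W_i$ on this vector is bounded, and above $G_i$ it is at most $c(|p_i|^2 + |g_i|^2)\nu_{n+1}$. Write $A = \overline{B_s}\setminus B_r$. Minimality, \eqref{eqn:bad} and the strong convergence of $v_i$ give
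\[
\mu(B_s) \leq \frac12\int_{K \cap B_r}|Dw|^2 + c\mu(A) + c\int_{K \cap A}\big(|v - w|^2|D\chi|^2 + |Dw|^2\big),\]
with $c$ independent of $r,s,\chi,w$. By density this holds for every $w \in W^{1,2}(D)$. Choose $r$ with $\mu(\del B_r) = 0$, take $w = v$ outside $B_r$, and let $s \downarrow r$. We obtain $\mu(B_r) \leq \frac12\int_{K \cap B_r}|Dw|^2$. In view of \eqref{eqn:lsc}, $v$ is weakly harmonic with Neumann condition on $\del K$, and equality holds in \eqref{eqn:lsc}.

\textbf{Step 4: Tilting.} Near $0$, $K$ agrees with the cone $K_0$ cut out by the constraints with $d_j = 0$. The product $K_0 \times \R$ is a linear image, of bounded distortion, of one of finitely many cones. So Lemma \ref{lem:linear} applies to $v$ with an exponent $\gamma = \gamma(\Omega,\lambda)$, and gives a vector $a \in S(K_0)$. We take any $\alpha \in (0,\min\{\gamma, 1/2\})$.

Choose $a_i \to a$ parallel to the bounding hyperplanes of $K_i$ with $d_j = 0$. By the inverse function theorem there are $q_i = \cE_i^{1/2}(a + o(1))$ such that the horizontal part of $D\Phi_i(-q_i,1)$ is $-\cE_i^{1/2}a_i$. By Euler's identity, the vertical part is $1 - \frac12\cE_i|a|^2 + o(\cE_i)$. Let $\nu_i'$ be the unit vector in the direction $(-q_i,1)$. Then
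\begin{align*}
&\cE_i^{-1}\int_{M_i \cap (B_\rho^n \times \R)} \big(\Phi_i(\nu) - D\Phi_i(\nu_i')\cdot\nu\big) \\
&\qquad = \cE_i^{-1}\mu_i(B_\rho) - a_i\cdot Dv_i(D_i \cap B_\rho) + \tfrac12|a|^2|K_i \cap B_\rho| + o(1).
\end{align*}
The right side converges to $\frac12\int_{K \cap B_\rho}|Dv - a|^2 \leq C\rho^{n+2\gamma}$. Here $C$ may depend on $K$, but not on $\rho$.

Return to the original coordinates and use \eqref{eqn:convex}. For $\rho$ small and fixed, and $i$ large, we find $\exc(0,\rho,\nu_i') \leq \rho^{2\alpha}\cE_i$. Moreover $B_\rho$ meets no hyperplane with $d_j > 0$, so $\nu_i'$ is admissible there. Since $\rho \geq \eps_i$ eventually, this is a contradiction.
\end{proof}

\section{Regularity}\label{sec:reg}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\cE = \exc(0,3/4,\nu_0) + \kappa$. Consider first a sequence along which the left side of \eqref{eqn:main-hyp} tends to zero, and let $\varphi \in C^1_c(B_1)$. Since $e$ is tangent to all faces, $\int_M \varphi\, e\cdot\nu_E = \int_E e\cdot D\varphi$. Together with Lemma \ref{lem:basic}(2) this gives $\int_M \varphi\,(\Phi(0,\nu_E) - e\cdot\nu_E) \to 0$. So $\cE \to 0$ by \eqref{eqn:convex}. Also $M \to \nu_0^\perp \cap \Omega$ locally in Hausdorff distance.

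Now let $\delta$ be small and $x \in M \cap B_{1/2}$. Remark \ref{rem:adjust} gives a vector $\nu_1$, admissible in $B_{1/4}(x)$, with $|\nu_1 - \nu_0| \leq c\kappa$. Iterating Proposition \ref{prop:decay} gives radii $r_1 = 1/4$, $r_{k+1} \in [\eps r_k, r_k/2]$, and vectors $\nu_k$ admissible in $B_{r_k}(x)$, with
\[
\exc(x,r_k,\nu_k) \leq c\,r_k^{2\alpha}\cE .
\]
By the lower perimeter bound, $|\nu_{k+1} - \nu_k|^2 \leq c\,r_k^{2\alpha}\cE$. So $\nu_k$ converges to a vector $\nu(x)$ with $D\Phi(x,\nu(x)) \in S(T_x\Omega)$, and
\[
|\nu(x) - \nu_0|^2 \leq c\cE, \qquad \exc(x,r,\nu(x)) \leq c\,r^{2\alpha}\cE \quad \forall r \leq 1/4 .
\]
Thus $\nu = \nu_E$ on the reduced boundary. Comparing the excesses in $B_r(y) \subset B_{2r}(x)$, where $r = |x-y|$, gives $|\nu(x) - \nu(y)| \leq c\cE^{1/2}|x-y|^\alpha$.

Use $e$ as the vertical direction over $\nu_0^\perp$. In a fixed smaller cylinder $M$ lies in a thin slab and has no steep points, so almost every vertical line crosses it once. Hence $E$ is the subgraph of a function $u$, whose distributional gradient is the bounded function determined by $\nu$. So $u$ is Lipschitz, and the H\"older bound on $\nu$ gives \eqref{eqn:main-concl}.
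\end{proof}

\section{Minimizing cones}\label{sec:cones}

In this section a \emph{minimizing cone} is a dilation-invariant set $E$, with $M \neq \emptyset$, which locally minimizes
\[
\Phi(\nu) = |\nu| - b\cdot\nu
\]
in a polyhedral cone domain $\Omega$. Here $b$ is constant and $|b| < 1$. The problem depends only on the numbers $b\cdot N_j$, so we take $b \perp S(\Omega)$. We call the plane $\nu^\perp$, and the set $\Omega \cap \{ x\cdot\nu < 0\}$, \emph{admissible} if $|\nu| = 1$ and $\nu - b \in S(\Omega)$. A pointed $\Omega$ has no admissible planes.

\begin{lemma}\label{lem:cones}
Under the hypotheses of Theorem \ref{thm:partial}, every blow-up of $E$ at $x \in M$ is a minimizing cone in $T_x\Omega$. The point $x$ is regular if and only if some blow-up is admissible.
\end{lemma}

\begin{proof}
This is the capillary monotonicity formula (compare \cite{KT}). Work in a chart at $x = 0$. Let $m(r)$ be the energy \eqref{eqn:energy} in $B_r$, with $h = 0$ and with the metric and the $\sigma_j$ frozen at $0$. Let
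\[
l(r) = \haus^{n-1}(M \cap \del B_r) - \int_{\del\Omega \cap \del B_r}\sigma 1_E .
\]
Comparison with the cone over $E \cap \del B_r$ gives $m \leq rl/n + cr^{n+1}$ for a.e. $r$. By the coarea formula, $dm - l\,dr$ is the image under $x \mapsto |x|$ of the measure $(1 - |\nabla^M|x||)\haus^n\llcorner M$. Since $|m| \leq cr^n$, integrating $d(r^{-n}m)$ shows that $|x|^{-n-2}(x\cdot\nu_E)^2$ is integrable on $M$ near $0$. So blow-ups are cones, and they minimize by Lemma \ref{lem:basic}. The last assertion follows from Theorem \ref{thm:main} in one direction, and from Young's law in the other.
\end{proof}

\begin{theorem}\label{thm:cones}
Suppose $n \leq 2$, or $n = 3$ and $S(\Omega) \neq \{0\}$. Then every minimizing cone in $\Omega$ is admissible.
\end{theorem}

We first exclude several sheets.

\begin{lemma}\label{lem:sheets}
Let $n \leq 3$, and let $E$ be a minimizing cone. Suppose $M$ is a finite union of admissible planes intersected with $\Omega$, each oriented by $\nu_E$, and that these sets meet only at $0$. Then there is only one of them.
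\end{lemma}

\begin{proof}
This is classical if $\Omega = \R^{n+1}$. Otherwise write points as $(z,y) \in K \times S(\Omega)$. Two distinct sheets have equations $b\cdot z + e\cdot y = 0$ and $b\cdot z + e'\cdot y = 0$, where $|e| = |e'| \neq 0$. They meet away from $0$ unless $e' = -e$, $\dim S(\Omega) = 1$, and $b\cdot z \neq 0$ on $K \setminus \{0\}$. Put $\beta = |b|$, $\mu = \sqrt{1-\beta^2}$, $k = \beta/\mu$ and $\zeta = b\cdot z/\beta$. Replacing $(E,b)$ by $(\Omega\setminus E,-b)$ if necessary, we have $\zeta \geq 0$ on $K$ and $E = \{ |y| > k\zeta \}$.

We open a neck, replacing $E$ by $\{\zeta < 1\} \cup \{\zeta \geq 1,\ |y| > f(\zeta)\}$, where $f(1) = 0$. Up to a constant factor its energy is
\[
\int_1 \zeta^{n-1}G(f')\,d\zeta, \qquad G(p) = \sqrt{1+p^2} - \beta p,
\]
while that of $E$ is $\int_0 \zeta^{n-1}\mu\,d\zeta$. For $p = kq$ with $q > 1$,
\[
G(p) - \mu = \frac{(\mu p - \beta)^2}{\sqrt{1+p^2} + \beta p + \mu} < \mu\frac{(q-1)^2}{2q} .
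\]
Take $f = k\sqrt{\zeta^2 - 1}$, and substitute $\zeta = \cosh s$. Since $\zeta^{n-1} \leq \zeta^2$ for $\zeta \geq 1$,
\[
\int_1^\infty \zeta^{n-1}(G(f') - \mu)\,d\zeta < \frac\mu2\int_0^\infty e^{-2s}\cosh s\,ds = \frac\mu3 \leq \int_0^1 \zeta^{n-1}\mu\,d\zeta .
\]
As $f - k\zeta = O(1/\zeta)$, we can join $f$ to $k\zeta$ on $[R,2R]$ at a cost $O(1/R)$. So $E$ is not minimizing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cones} when $n = 1$]
We use twice the following consequence of the coarea formula: if $g \in BV_{loc}$ is integer-valued and equals $1_E$ outside a bounded set, then $\{g \geq 1\}$ is a competitor with energy at most $\int_{\sint\Omega}\Phi(-Dg)$. We may therefore move one sheet of $M$ and ignore the others.

The case $\Omega = \R^2$ is classical. Otherwise $M$ is a finite union of rays. Let one have unit direction $d \in \sint\Omega$ and normal $\nu = Jd$, where $J$ is a rotation by $\pm\pi/2$. For $v \in \del\Omega$, replace the segment $[0,Rd]$ by $[v,Rd]$. Letting $R \to \infty$, minimality shows that the linear form $l(v) = D\Phi(\nu)\cdot Jv$ is non-positive on $\del\Omega$. But $l(d) = \Phi(\nu) > 0$. So $\Omega$ cannot be a wedge of angle less than $\pi$. If $\Omega$ is a half-plane then $l = 0$ on $\del\Omega$, so the ray is admissible. Now apply Lemma \ref{lem:sheets}.
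\end{proof}

A blow-up of a minimizing cone at $y \neq 0$ splits off the line $\R y$, and its cross-section is a minimizing cone. By induction and Lemma \ref{lem:cones}, we may thus assume in the remaining cases that $M$ is regular away from $0$.

\begin{proof}[Proof when $n = 2$]
A component $C$ of $M \setminus \{0\}$ is a two-dimensional minimal cone, so it lies in a plane $P = \nu^\perp$. Let $\Omega' \supset \Omega$ be the intersection of those defining half-spaces whose boundary meets $C$. Then $C$ is open and closed in $P \cap \Omega' \setminus \{0\}$, and so equals it. By Young's law, $e := \nu - b \in S(\Omega')$.

For a compactly supported Lipschitz function $\varphi$ on $P$, the surface $\{ x + \varphi(x)e : x \in C \}$ lies in $\Omega'$ and has its boundary in $\del\Omega'$. The integral of $e\cdot\nu$ over it does not depend on $\varphi$. So by \eqref{eqn:convex} its energy exceeds that of $C$ by at most $c\int|D\varphi|^2$. A logarithmic cutoff makes this arbitrarily small, with $\varphi = \pm1$ on $B_1$.

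If $e \notin S(\Omega)$, one of $\pm e$ lies outside $\Omega$. A fixed piece of the new surface then lies outside $\Omega$ and costs nothing, which contradicts minimality. So every component is admissible, and Lemma \ref{lem:sheets} applies.
\end{proof}

\begin{proof}[Proof when $n = 3$]
Fix a unit vector $v \in S(\Omega)$, and let $\Sigma$ be a component of $M \cap S^3$. At $y \in \Sigma$ the spine of $T_y\Omega$ contains both $y$ and a vector transverse to $M$. So $\Sigma$ meets only faces and codimension-two edges. It is a compact $C^{1,\alpha}$ minimal surface with finitely many corners, each of angle less than $\pi$. By elliptic regularity it is smooth away from the corners. If $d$ is the distance to the corners, scaled Schauder estimates give $|A| \leq cd^{\alpha-1}$ and $|\nabla A| \leq cd^{\alpha-2}$ for $A = \nabla\nu$.

We claim that $A = 0$. Suppose not.

Let $\eta$ and $\tau$ be the outer conormal and unit tangent of $\del\Sigma$, and put $q = \cot\theta\,A(\eta,\eta)$. Along the boundary, $N_j = -\cos\theta\,\nu + \sin\theta\,\eta$. Differentiating along $\tau$ gives $A(\tau,\eta) = 0$, and shows that the geodesic curvature of $\del\Sigma$ is
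\begin{equation}\label{eqn:kg}
k_g = \cot\theta\,A(\tau,\tau) = -q .
\end{equation}
Every vector $X$ tangent to the face satisfies $X\cdot\eta = \cot\theta\,X\cdot\nu$. Take $X = v$ and $X = \nu - b$, and recall that $\Delta\nu = -|A|^2\nu$. We find that $w = v\cdot\nu$ and $\phi_0 = 1 - b\cdot\nu > 0$ satisfy
\[
\Delta w + |A|^2w = 0, \quad \del_\eta w = qw, \qquad \Delta\phi_0 + |A|^2\phi_0 = |A|^2, \quad \del_\eta\phi_0 = q\phi_0 .
\]

The second variation of the cone \cite{RS} has angular part
\[
I(\phi) = \int_\Sigma \big(|\nabla\phi|^2 - |A|^2\phi^2\big) - \int_{\del\Sigma}q\phi^2 = \int_\Sigma \phi_0^2|\nabla(\phi/\phi_0)|^2 - |A|^2\phi^2/\phi_0 .
\]
Corners have zero capacity, and $|A|^2 \in L^p$ for some $p > 1$. So $I$ has a first eigenfunction $\psi$, which is H\"older continuous and positive up to the corners by the De Giorgi--Nash--Moser theory. Thus
\[
\Delta\psi + |A|^2\psi = \Lambda\psi, \qquad \del_\eta\psi = q\psi .
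\]
Since $I(\phi_0) < 0$ we have $\Lambda > 0$. Testing stability of the cone with $\chi(r)\psi$ gives $\int (r^2\chi'^2 - \Lambda\chi^2)\,dr \geq 0$ for all $\chi \in C^1_c(0,\infty)$. Hence
\begin{equation}\label{eqn:hardy}
0 < \Lambda \leq 1/4 .
\end{equation}

If $w \equiv 0$, then $A$ annihilates the tangential part of $v$, which is non-zero away from $\pm v$. As $A$ is trace-free this forces $A = 0$. So $f = w/\psi$ is not identically zero. Put $\xi = \nabla\log\psi$. Then
\begin{equation}\label{eqn:f}
\Delta f + 2\xi\cdot\nabla f = -\Lambda f, \qquad \del_\eta f = 0,
\end{equation}
and in particular $f$ is not constant. We can write \eqref{eqn:f} as $\dv(\psi^2\nabla f) = -\Lambda\psi^2f$. So by \eqref{eqn:schauder}, $f \in C^{1,\alpha}$ after decreasing $\alpha$. The Neumann conditions on two sides make $\nabla f$ vanish at each corner. Scaled Schauder estimates now give
\[
|\nabla f| \leq cd^\alpha, \qquad |\nabla^2f| + |\xi| \leq cd^{\alpha-1}.
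\]
The corners therefore contribute nothing to the following integrations by parts.

The Gauss curvature of $\Sigma$ is $1 - |A|^2/2$. Bochner's formula and \eqref{eqn:kg} give
\begin{align*}
\int_\Sigma |\nabla^2f|^2 - (\Delta f)^2 + (1 - \tfrac12|A|^2)|\nabla f|^2 &= \int_{\del\Sigma}q|\nabla f|^2 = \int_\Sigma\dv(|\nabla f|^2\xi) \\
&= \int_\Sigma 2\nabla^2f(\nabla f,\xi) + (\Lambda - |A|^2 - |\xi|^2)|\nabla f|^2 .
\end{align*}
Let $H$ be the trace-free part of $\nabla^2f$. Rearranging,
\[
\int_\Sigma |H - \nabla f\otimes\xi|^2 + (1 - \Lambda + \tfrac12|A|^2)|\nabla f|^2 = \frac12\int_\Sigma\Delta f\,(\Delta f + 2\xi\cdot\nabla f) = \frac\Lambda2\int_\Sigma|\nabla f|^2 ,
\]
where the last step uses \eqref{eqn:f}. Therefore $\Lambda \geq 2/3$. This contradicts \eqref{eqn:hardy} and proves the claim.

It follows that $\Sigma = \nu^\perp \cap \Omega \cap S^3$ for a constant vector $\nu$. If $v\cdot\nu \neq 0$, this plane meets every face, and is admissible by Young's law. If $v\cdot\nu = 0$, then $v$ is a regular point of $M$ with $T_v\Omega = \Omega$, and again the plane is admissible. Lemma \ref{lem:sheets} completes the proof.
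\end{proof}

The cancellation \eqref{eqn:kg} also underlies the Gauss--Bonnet argument of Caffarelli--Jerison--Kenig \cite{CJK} for the one-phase problem; see \cite{CEL} for the capillary case. That argument shows that the link is a disk, which is not enough when there are corners.

\begin{proof}[Proof of Theorem \ref{thm:partial}]
Parts (1) and (2) follow from Lemma \ref{lem:cones} and Theorem \ref{thm:cones}.

By Theorem \ref{thm:main} and Remark \ref{rem:adjust}, a limit of singular points of a sequence as in Lemma \ref{lem:basic}(2) is singular. So Federer's dimension reduction applies (see \cite[Chapter 28]{Ma}). Suppose $\haus^s(\sing M \setminus \del_{n-3}\Omega) > 0$ for some $s > n-4$. Blowing up repeatedly at points of positive upper $\haus^s_\infty$-density produces a singular minimizing cone with $n-3$ independent translation symmetries. The first tangent domain has spine of dimension at least $n-2$, and spines only grow under blow-up. So the cross-section is a singular three-dimensional minimizing cone, in a domain with non-trivial spine. This contradicts Theorem \ref{thm:cones}. Since $\dim\del_{n-3}\Omega \leq n-3$, part (3) follows.
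\end{proof}

\section{Singular minimizers}\label{sec:examples}

We prove minimality by sub-calibration, in the spirit of \cite{DP}.

\begin{lemma}\label{lem:calib}
Let $\Omega$ be a polyhedral cone domain with constant $\sigma_j$, and $h = 0$. Let $X$ be continuous on $\Omega\setminus\{0\}$, with $|X| \leq 1$, $X = \nu_E$ on $M$, and distributional divergence integrable on bounded sets. Suppose
\begin{equation}\label{eqn:calib}
\dv X \geq 0 \ \text{ in } \sint\Omega \setminus E, \qquad X\cdot N_j + \sigma_j \leq 0 \ \text{ on the $j$-th face outside } E,
\end{equation}
and that both inequalities are reversed in $E$. Then $E$ locally minimizes $\cA$.
\end{lemma}

\begin{proof}
If $E\Delta F$ is bounded, the divergence theorem gives
\[
\cA(F) - \cA(E) \geq \int_\Omega(1_F - 1_E)\dv X - \int_{\del\Omega}(1_F - 1_E)(X\cdot N + \sigma) \geq 0 . \qedhere
\]
\end{proof}

The same field shows that $E \times \R^k$ minimizes in $\Omega\times\R^k$.

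\subsection{Two sheets in $\R^5$}

The configuration excluded in Lemma \ref{lem:sheets} can be minimizing in one more dimension.

\begin{prop}\label{prop:double}
Let $K \subset \R^4$ be a polyhedral cone domain and $b \in \R^4$, with $\beta = |b| \in (0,1)$. Put $\zeta = b\cdot z/\beta$, $\mu = \sqrt{1-\beta^2}$ and $\tau = \mu/\beta$. Suppose $|z| \leq R\zeta$ on $K$, where $R > 0$ and $\tau^2R^2 \leq 5/3$. Then $E = \{ (z,y) : \zeta < \tau|y| \}$ minimizes in $K\times\R$, with $\sigma_j = -b\cdot N_j$.
\end{prop}

\begin{proof}
For $|q| \leq 1$ put
\[
a(q) = \tfrac38(1 - q^2), \qquad g(q) = \tfrac18(9q - q^3),
\]
and for $|q| \geq 1$ put $a = 0$, $g = \operatorname{sign}q$. With $q = \tau y/\zeta$, define
\[
X = b + \mu\tau\,a(q)\frac z\zeta - \mu\,g(q)\,e_y .
\]
Then $X = \nu_E$ on $M$, and $X\cdot N_j = -\sigma_j$ on the faces. Also $\dv X = \mu\tau\zeta^{-1}(3a - qa' - g') = 0$. Finally, $1 - 2a - g^2 = a^2(16 - q^2)/9$ for $|q| \leq 1$. Hence
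\[
1 - |X|^2 = \mu^2\big(1 - 2a - g^2 - \tau^2a^2|z|^2/\zeta^2\big) \geq \mu^2a^2\big(\tfrac53 - \tau^2R^2\big) \geq 0 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(3)]
In the orthant take $b = \sigma(1,1,1,1)$, so that $\beta = 2\sigma$ and $R = 2$. The hypothesis becomes $3/17 \leq \sigma^2 < 1/4$.

For a general angle we may assume $\sigma > 0$, by passing to complements. Let $K$ be the cone over a regular tetrahedron, with unit axis $e$ and $N_j\cdot e = -\sigma/\beta$, and let $b = \beta e$. As $\beta\uparrow1$, $R$ stays bounded and $\tau \to 0$. For $i \neq j$ we have $N_i\cdot N_j = (4\sigma^2/\beta^2 - 1)/3$, so $K$ is non-obtuse once $\beta \geq 2\sigma$.
\end{proof}

\subsection{Saddle cones in $\R^4$}

Write points of $\R^4$ as $x = (\bar x,t)$. We show that a plane through a vertex persists as a \emph{minimizing} cone when the faces and angles are perturbed.

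\begin{prop}\label{prop:saddle}
For $j = 1,\dots,4$, let the unit vectors $N_j(\eps)$ and the numbers $\sigma_j(\eps)$ depend smoothly on $\eps$, with $\sigma_j(0) = -N_j(0)\cdot e_4$. Let $\Omega_\eps = \bigcap_j\{ x\cdot N_j(\eps) \leq 0\}$. Suppose $K = \Omega_0\cap\{t = 0\}$ is a pointed cone over a convex quadrilateral $Q \subset S^2$, whose four sides come from the four constraints.

Then for $\eps$ small, $\Omega_\eps$ contains a minimizing cone for the coefficients $\sigma_j(\eps)$, whose link is a $C^{1,\alpha}$ perturbation of $Q$ meeting all four faces.
\end{prop}

\begin{proof}
\textbf{Step 1: A stationary cone.} For small $\eps$ and $s$, the slices $\Omega_\eps\cap S^3\cap\{t = s\}$ form a smooth family of curvilinear quadrilaterals. Parametrize them smoothly by $Q$, starting from the identity, and extend homogeneously. This gives diffeomorphisms
\[
\Psi_\eps : (K\setminus\{0\})\times(-s_0,s_0) \to \Omega_\eps\cap\{ |t| < s_0|x| \},
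\]
which are $1$-homogeneous in $z \in K$, respect the faces, and satisfy $s = t/|x|$.

On the image choose smooth $0$-homogeneous fields $b_\eps$, depending smoothly on $\eps$, with $b_0 = e_4$ and $b_\eps\cdot N_j(\eps) = -\sigma_j(\eps)$ on the faces. A partition of unity does this, since the normals at each point are independent. The field $\del_s\Psi_\eps$ is tangent to the faces. By adding a multiple of it, found by integrating in $s$, we arrange $\dv b_\eps = 0$. Then the energy of $\Psi_\eps(\{s < u(z)\})$ is, up to a constant, $\int_K L(z,u,Du)\,dz$, where
\[
L(z,s,p) = |Z| - b_\eps\cdot Z, \qquad Z = Z(z,s,p) = (\operatorname{cof}D\Psi_\eps)(-p,1).
\]
The Euler--Lagrange equation is
\begin{equation}\label{eqn:EL}
\dv L_p = L_s \ \text{ in } K, \qquad L_p \ \text{ tangent to } \del K .
\end{equation}

For $0$-homogeneous $u$, this is a divergence-form equation on $Q$ with zero boundary flux, and its coefficients are smooth functions of $\eps$, $u$ and $\nabla u$. At $\eps = 0$ it has the solution $u = 0$. The quadratic part of the energy there is $\frac12\int|D(|z|u)|^2$, so the linearization is $\Delta_Q + 2$ with Neumann condition. By Lemma \ref{lem:linear} this operator has no kernel. So \eqref{eqn:schauder} and the contraction principle give a solution with $\|u\|_{C^{1,\alpha}(Q)} \leq c|\eps|$. Let $E$ be the part of $\Omega_\eps$ below the resulting cone, and put $\tilde s = s - u(z)$.

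\textbf{Step 2: A strict sub-calibration of the plane.} Choose $p_\pm \in \pm\sint\Omega_0$ with $p_\pm\cdot e_4 = -1$, and $v \in K\cap\sint\Omega_0$ with $|v| = 1/4$. On $\{\pm t \geq 0\}$ put
\[
x' = x + tp_\pm, \qquad \varrho^2 = |x'|^2 + t^2, \qquad V = x + \tfrac54tp_\pm, \qquad Y = \frac t{\varrho^2}(V + \varrho v).
\]
The field $Y$ is continuous away from $0$, and vanishes on $\{t = 0\}$. In the linear coordinates $(x',t) \in \R^3\times\R$ we have $V = (x',-t/4)$. So $\dv V = 11/4$, and the derivative of $\log(|t|/\varrho^2)$ along $V$ is at least $-9/4$. Also $|\dv(tv/\varrho)| \leq |t|/(4\varrho^2)$. Therefore
\begin{equation}\label{eqn:Y}
t\dv Y \geq \frac{t^2}{4\varrho^2}, \qquad Y\cdot e_4 = -\frac{t^2}{4\varrho^2}, \qquad t\,Y\cdot N_j(\eps) \leq -\frac{t^2}{c\varrho},
\end{equation}
the last holding on the $j$-th face of $\Omega_\eps$ for all small $\eps$. Since $|Y| \leq c|t|/\varrho$, we can fix $\delta > 0$ so small that
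\begin{equation}\label{eqn:strict}
1 - |e_4 + \delta Y|^2 \geq \frac{\delta t^2}{4\varrho^2} .
\end{equation}

\textbf{Step 3: Transfer to the cone.} For a $C^1$ diffeomorphism $\Theta$, write $\Theta_*X = (D\Theta\,X/\det D\Theta)\circ\Theta^{-1}$. This operation preserves fluxes through hypersurfaces. Define
\[
X_0 = b_\eps + (\Psi_\eps)_*\big(-L_p,\ L - L_p\cdot Du + \tilde sL_s\big),
\]
with $L$, $L_p$, $L_s$ evaluated at $(z,u(z),Du(z))$. By \eqref{eqn:EL}, $X_0$ is divergence-free and $X_0\cdot N_j = -\sigma_j$ on the faces. By construction, $|Z| - X_0\cdot Z$ is the difference between $L(z,s,p)$ and its first-order Taylor polynomial at $(s,p) = (u,Du)$. Let $\nu = Z/|Z|$, evaluated at $(z,s,Du)$. It follows that $X_0 = \nu$ at $\tilde s = 0$, and that
\[
X_0 - \nu = O(\tilde s), \qquad X_0\cdot\nu = 1 + O(\tilde s^2).
\]

Let $\Theta$ be the map sending $\Psi_0(z,s)$ to $\Psi_\eps(z,s + u(z))$. On $\{|s| \leq s_0/2\}$ set
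\[
X_1 = X_0 + \delta\,\Theta_*Y .
\]
Then $X_1 = \nu_E$ on $M$. By \eqref{eqn:Y}, $X_1$ satisfies the sign conditions of Lemma \ref{lem:calib}, and does so strictly, uniformly in $\eps$, where $|s| \geq s_0/4$.

We check that $|X_1| \leq 1$. Since $Y = O(s)$ and $|x|\,Y\cdot Ds = O(s^2)$, we have $\Theta_*Y = O(\tilde s)$ and $\Theta_*Y\cdot\nu = O(\tilde s^2)$. On each side $\{\pm\tilde s \geq 0\}$, the quantity $1 - |X_1|^2$ is a smooth function of $z/|z|$, of $\tilde s$, and of the parameters $(\eps, u(z), |z|Du(z))$. We have just seen that it is $O(\tilde s^2)$ for all values of these parameters. So $(1 - |X_1|^2)/\tilde s^2$ is continuous in all its variables. By \eqref{eqn:strict} it has a positive lower bound when the parameters vanish, and hence it is positive for $\eps$ small.

Finally let $\chi(s)$ be a cutoff equal to $1$ for $|s| \leq s_0/4$ and to $0$ for $|s| \geq s_0/2$, and put
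\[
X = \chi X_1 + (1-\chi)(e_4 + \delta Y).
\]
Where $|s| \geq s_0/4$ and $\eps$ is small, $e_4 + \delta Y$ also satisfies the sign conditions strictly, by \eqref{eqn:Y}. The additional term $D\chi\cdot(X_1 - e_4 - \delta Y)$ in $\dv X$ is $O(\eps/|x|)$. So Lemma \ref{lem:calib} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(1), (2)]
It suffices to find families as in Proposition \ref{prop:saddle} such that, for small $\eps > 0$, the $N_j$ are independent and the solution of $b\cdot N_j = -\sigma_j$ has $|b| < 1$. Then \eqref{eqn:CF} holds. Moreover the cone is not planar, since by Young's law its unit normal would equal $b$.

For (1), put $k = \sqrt{(1-\sigma^2)/2}$ and $a = ke_3 + \sigma e_4$, and let $e$ be a unit vector orthogonal to $e_1$, $e_2$ and $a$. Take the four normals
\[
N_{i,\pm}(\eps) = (\pm ke_i - a)\cos\eps + (-1)^ie\sin\eps, \qquad i = 1,2 .
\]
Then $K = \{ x_3 \geq |x_1|,\ x_3 \geq |x_2| \}$, and the normals are independent for small $\eps > 0$. We have $b = \sigma a/(|a|^2\cos\eps)$, which has length less than $1$ because $|a| > |\sigma|$.

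For (2), keep the orthant fixed, and let $b_0 = \frac12(1,1,-1,-1)$ play the role of $e_4$. The plane $x_1 + x_2 = x_3 + x_4$ cuts the orthant in a pointed cone with four sides. Take $\sigma(\eps) = (1-\eps)b_0$, so that $b = (1-\eps)b_0$.
\end{proof}

\end{document}
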